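\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[left=3.5cm, right=3.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calF}{\mathcal{F}}
\DeclareMathOperator{\Bx}{Box}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\wall}{wall}
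\DeclareMathOperator{\cut}{cut}

\begin{document}

\title[Extreme submodular functions from non-interfering cuts]
{Extreme submodular functions from non-interfering cuts: The growth rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cone of submodular functions on an $n$-element set has
$8^{(1+o(1))2^n}$ extreme rays. The same number counts Minkowski indecomposable
generalized permutohedra. The best earlier bounds that we know of are
$2^{2^{n-2}}$ and $n^{2^n}$. We also determine the growth rate of the whole face
polynomial of the cone. In particular, generalized permutohedra in $\RR^n$ have
$(11.57\ldots)^{(1+o(1))2^n}$ distinct normal fans. The lower bounds share a
theme with the face enumeration of split matroid polytopes: cuts are allowed
to interact only along prescribed modular pairs, and these pairs are accounted
for one at a time by a hyperplane-cut formula.
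\end{abstract}

\maketitle

\section{Introduction}

Submodular functions are studied as polymatroids in optimization \cite{edm70}, as
convex games in economics \cite{sha71}, as generalized permutohedra in geometry
\cite{pos09}, and as models of conditional independence in statistics
\cite{stu05,mpssw09}. Modulo modular functions, those on a ground set of size $n$
form a pointed polyhedral cone $\calS_n$. Its facets are easy to list, but its
extreme rays are not, as Edmonds already pointed out in \cite{edm70}.

Even the number $t_n$ of these rays is poorly understood. One has $t_3=5$,
$t_4=37$ and $t_5=117978$, see \cite{sha71,sbk00}. Nguyen \cite{ngu78} proved
that the rank functions of connected matroids are extreme. Together with the
sparse paving matroids of Knuth \cite{knu74}, this gives
$\log t_n=\Omega(2^n/n^{3/2})$, and by \cite{bpp15} matroids cannot give more.
The best bounds we are aware of are those of Loho, Padrol and Poullot
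\cite{lpp25},
\[ 2^{n-2}\le \log_2 t_n\le 2^n\log_2 n, \]
which leave open the order of magnitude of $\log t_n$. We determine this order
together with the leading constant, and we do the same for the number of faces.

We borrow one theme from the geometry of \emph{split matroids} \cite{js17}, whose
polytopes arise from a hypersimplex by cuts that do not interfere with each other.
Extending work of Ferroni and Schr\"oter \cite{fs25}, Faustini and Vargas
\cite{fv25} compute face-counting invariants of these polytopes from two facts.
First, cuts interact only through \emph{modular pairs}. Second, a
\emph{hyperplane-cut formula} records the effect of each cut. A count involving
exponentially many cuts thereby separates into local contributions.

Cuts and modular pairs also appear in our construction. A submodular function
prescribes one cut for each subset of the ground set, and its face in $\calS_n$
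records which pairs of subsets are modular. We move all the cuts within a range
where only a designed family of modular pairs can occur. The admissible
displacements form a polytope, obtained from a cube by one further cut for each
pair. We arrange these cuts in rounds so that those in one round do not interfere,
and a cut formula then counts the faces.

Some other ideas have known origins. Our upper bound follows the method that
Graham, Yao and Yao \cite{gyy80} used for the metric cone, which identifies a face
by a short integer combination of its equations. The analysis of the rounds is a
simple instance of random greedy packing \cite{rod85,spe95}. Building submodular
functions fibre by fibre is in the spirit of \cite{lpp25}, and
Lemma~\ref{lm:Scale} is a variant of Nguyen's argument. The proof of the main
theorem uses none of these works as a black box.

\subsection*{Results and structure of the paper}
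In Section~\ref{sec:Counting} we describe the faces of $\calS_n$ by modular pairs
and prove the upper bounds. Section~\ref{sec:Cuts} gives the cut formula for one
round, Lemma~\ref{lm:Cut}, and finds weights on faces whose total is unchanged by
cutting.

Section~\ref{sec:Geometry} constructs the rounds. They must come from an actual
submodular function, and they must be sufficiently independent of each other.
A decision tree achieves both. The outcome is Proposition~\ref{prop:Box}, which
provides polytopes of submodular functions with many vertices.

Section~\ref{sec:Rays} converts these vertices into extreme rays, at the cost of a
vanishing proportion of the subsets of the ground set. For $y>0$ put
\[
 \Psi_n(y)=\sum_{\calF\text{ face of }\calS_n}y^{\codim\calF},
 \qquad
 \Phi(y)=\frac{(1+y)^{1/4}+y^{1/4}}{(1+y)^{1/4}-y^{1/4}} .
\]
Our main result is the following.

\begin{theorem}\label{thm:MainIntro}
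The number of extreme rays of $\calS_n$ satisfies $t_n\le 8^{2^n}$ and
\[ \lim_{n\to\infty}t_n^{1/2^n}=8 . \]
Moreover, for every $y>0$ we have $\Psi_n(y)\le\Phi(y)^{2^n}$ and
\[ \lim_{n\to\infty}\Psi_n(y)^{1/2^n}=\Phi(y). \]
\end{theorem}

Section~\ref{sec:Applications} draws consequences for generalized permutohedra and
lists some open questions.

\subsection*{Notation}
We use the following conventions.
\begin{itemize}
\item Subsets of a finite set $E$ are called \emph{points} of $2^E$ and are
identified with their indicator vectors. The points $S$ and $S+i=S\cup\{i\}$, for
$i\notin S$, are \emph{neighbours} and form an \emph{edge}. Connectedness refers
to this graph.
\item A \emph{square} $\sigma$ with \emph{directions} $i\ne j$ consists of four
\emph{corners} $S$, $S+i$, $S+j$, $S+i+j$, where $i,j\notin S$.
\item For $f:2^E\to\RR$ we write $\partial_if(S)=f(S+i)-f(S)$. The \emph{slack} of
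$f$ on $\sigma$ is $\delta_\sigma f=\partial_if(S)-\partial_if(S+j)$, and $\sigma$
is \emph{tight} for $f$ if $\delta_\sigma f=0$.
\item A point of $2^{U\sqcup W}$ is written $(u,w)$ with $u\subset U$ and
$w\subset W$.
\item $v(Q)$ is the number of vertices of a polytope $Q$.
\end{itemize}

\section{Counting faces of the submodular cone}\label{sec:Counting}

\subsection{Faces and modular pairs}
A function $f:2^E\to\RR$ is \emph{submodular} if all its slacks are non-negative.
It is \emph{modular} if they all vanish, that is, if it is an affine function of
the indicator vector. Let $|E|=n\ge2$. Each class modulo modular functions has a
unique member that vanishes on the sets of size at most one. Thus $\calS_n$ is a
pointed cone in $\RR^d$, where $d=2^n-n-1$. It is full-dimensional, because
$-\binom{|S|}{2}$ has slack $1$ on every square.

The smallest face of $\calS_n$ containing $f$ is cut out by the equations
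$\delta_\sigma=0$ for the squares $\sigma$ that are tight for $f$. Its codimension
is the rank of these equations.

Geometrically, a submodular $f$ with $f(\varnothing)=0$ defines a generalized
permutohedron by the cuts $x(S)\le f(S)$ inside the hyperplane $x(E)=f(E)$. If the
cuts for $S$ and $S'$ meet on this polytope, then
$f(S)+f(S')=f(S\cup S')+f(S\cap S')$, so $S$ and $S'$ form a modular pair; compare
\cite[Section~4.1]{fv25}. Tight squares are the modular pairs of the form
$\{S+i,S+j\}$.

\subsection{The upper bounds}
Given $y>0$, let $x=(y/(1+y))^{1/4}$. Then $0<x<1$ and
\begin{align}\label{eq:x}
 y=\sum_{m\ge1}x^{4m},\qquad \Phi(y)=\frac{1+x}{1-x}=\sum_{m\in\ZZ}x^{|m|}.
\end{align}

\begin{proposition}\label{prop:Upper}
We have $\Psi_n(y)\le\Phi(y)^d$ for all $y>0$, and $t_n\le8^{2^n}$.
\end{proposition}

\begin{proof}
Each functional $\delta_\sigma$ on $\RR^d$ is an integer vector of $\ell_1$-norm at
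most $4$. For each face $\calF$, of codimension $j$, fix $j$ linearly independent
such functionals $\delta_1,\dots,\delta_j$ that vanish on $\calF$. For positive
integers $m_1,\dots,m_j$, the zero set of $p=\sum m_i\delta_i$ in $\calS_n$ is
exactly $\calF$. Hence $p$ determines $\calF$, and then also the $m_i$. As
$\|p\|_1\le4\sum m_i$, Equation~\eqref{eq:x} gives
\[
 \Psi_n(y)=\sum_{\calF}\ \sum_{m_1,\dots,m_j\ge1}x^{4(m_1+\dots+m_j)}
 \le\sum_{p\in\ZZ^d}x^{\|p\|_1}=\Phi(y)^d .
\]

Next, $\Phi(y)=\coth\bigl(\frac18\ln(1+1/y)\bigr)\le8y+9$, since
$\coth t\le1+1/t$ and $\ln(1+1/y)\ge1/(1+y)$. Rays have codimension $d-1$, so
$t_n\le y\,(8+9/y)^d$. The choice $y=9d/8$ yields
$t_n\le\frac{9e}{8}\,d\,8^d\le8^{2^n}$.
\end{proof}

\subsection{Stacking fibres}
Functions on a small ground set can be placed side by side without creating new
modular pairs.

\begin{lemma}\label{lm:Fibres}
Let $(f_w)_{w\subset W}$ be functions on $2^U$, and set
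\[ F(u,w)=f_w(u)-K\left(|u||w|+\tbinom{|w|}{2}\right). \]
On a square with both directions in $U$, the slack of $F$ is that of the
corresponding $f_w$. On every other square it is at least
$K-4\max_{u,w}|f_w(u)|$. Consequently $\Psi_{m+k}(y)\ge\Psi_m(y)^{2^k}$.
\end{lemma}

\begin{proof}
The function $-|u||w|-\binom{|w|}{2}$ has slack $0$ on squares of the first kind
and slack $1$ on all others. For the last claim, let $|U|=m$ and $|W|=k$, choose a
face of $\calS_m$ for each $w$, and take $f_w$ in its relative interior. For large
$K$ the function $F$ is submodular and its tight squares are exactly those of the
$f_w$. Distinct choices therefore give distinct faces of $\calS_{m+k}$. The
codimensions add, because different fibres involve disjoint sets of points.
\end{proof}

\section{Cuts of the cube, and the case of one round}\label{sec:Cuts}

\subsection{Boxes around a submodular function}
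Let $U$ be a finite set and $D=2^{|U|}$. For a submodular function $\beta$ on
$2^U$ we define the polytope
\[ \Bx(\beta)=\{\,g:2^U\to[-1,1] \;:\; \beta+g\text{ is submodular}\,\}. \]
It lies in the cube $[-1,1]^D$, whose $2D$ inequalities $1\mp g(u)\ge0$ we call
\emph{walls}. For a square $\sigma$, let $s_\sigma(u)=1$ at its top and bottom
corners and $s_\sigma(u)=-1$ at the other two. If $\delta_\sigma\beta=4-b$, then
the condition $\delta_\sigma(\beta+g)\ge0$ reads
\begin{align}\label{eq:Cut}
 \sum_{u\in\sigma}\bigl(1-s_\sigma(u)g(u)\bigr)\ge b .
\end{align}
For $b<0$ this holds strictly on the whole cube. For small $b>0$ it cuts off the
face where four walls meet. We refer to these as the \emph{walls of $\sigma$}, and
to \eqref{eq:Cut} as the \emph{cut of size $b$} at $\sigma$.

\subsection{A cut formula}
\begin{definition}
Let $\ell_i\ge0$, for $i$ in a finite set $I$, be affine inequalities on $\RR^D$
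that define a non-empty polytope $Q$. The \emph{equality set} of $g\in Q$ is
$\{i:\ell_i(g)=0\}$. The system is \emph{simple} if, in every equality set, the
linear parts of the $\ell_i$ are linearly independent.
\end{definition}

In a simple system, every subset of an equality set is again an equality set. The
equality sets correspond to the non-empty faces of $Q$, and those of size $D$ to
the vertices. The next lemma plays the role of the cut formula for the $f$-vector
in \cite[Section~5.3]{fv25}.

\begin{lemma}\label{lm:Cut}
Take a simple system, and pairwise disjoint $4$-subsets $I_1,\dots,I_m$ of $I$.
Add the cuts $\sum_{i\in I_k}\ell_i\ge b$ for $k=1,\dots,m$. For all sufficiently
small $b>0$ the new system is simple, and each of its equality sets arises exactly
once from the following rule. Start from an old equality set $X$. For every $k$
with $I_k\subset X$, replace $I_k$ by the $k$-th cut together with any proper
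subset of $I_k$. Every set produced by this rule is a new equality set.
\end{lemma}

\begin{proof}
If $X\subset I$ is not an equality set, then $\max_{i\in X}\ell_i$ has a positive
minimum on $Q$. Take $b$ below all these minima. Let $X'$ be the new equality set
of a point $g$. Let $X$ consist of $X'\cap I$ and of all the $I_k$ whose cut lies
in $X'$. Then $\ell_i(g)\le b$ for $i\in X$, so $X$ is an old equality set. No
$I_k$ is contained in $X'$, as $g$ satisfies the $k$-th cut. Since the $I_k$ are
disjoint, it follows that $X'$ arises from $X$ by the rule, and from no other set.
The linear parts in $X'$ are independent because those in $X$ are.

Conversely, let $X'$ arise from $X$, and let $g\in Q$ have equality set $X$. By
independence there is a vector $h$ with the following properties:
$\ell_i(g+h)=0$ for $i\in X\cap X'$, $\ell_i(g+h)>0$ for $i\in X\setminus X'$, and
$\sum_{i\in I_k}\ell_i(g+h)=1$ whenever $I_k\subset X$. At $g$, the functions
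$\ell_i$ with $i\notin X$ are positive, and so are the sums over those $I_k$ that
are not contained in $X$. Hence, for small $b$, the point $g+bh$ satisfies the new
system with equality set $X'$. There are finitely many pairs $(X,X')$, so one
threshold for $b$ serves them all.
\end{proof}

\begin{example}
For $|U|=2$ there is a single square. Its cut removes one vertex of the
$4$-dimensional cube and creates four, which gives $19$ vertices. Give each wall
the weight $\xi$ and the cut the weight $y$, and weight an equality set by the
product over its members. The cut replaces a term $\xi^4$ in the total weight by
$y\,((1+\xi)^4-\xi^4)$. The total is unchanged precisely when $\xi=x/(1-x)$, with
$x$ as in Equation~\eqref{eq:x}.
\end{example}

\subsection{Random faces}\label{sub:Random}
A \emph{round} is a family of pairwise disjoint squares of $2^U$. Given a sequence
of rounds with no square repeated, we start from the cube and apply
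Lemma~\ref{lm:Cut} to one round after another, with the walls of the squares as
the sets $I_k$. All cuts of a round get the same rational size in $(0,1)$, chosen
small enough for the lemma. The final system is simple.

We sample one of its equality sets as follows. Fix $p\in(0,1/2]$, and a
probability distribution $\mu$ on the proper subsets of a $4$-element set that is
invariant under permutations. Initially, each point $u$ independently
\emph{carries} the wall $g(u)\le1$ with probability $p$, the wall $g(u)\ge-1$ with
probability $p$, and no wall otherwise. In each round we apply the rule of
Lemma~\ref{lm:Cut}, drawing the proper subsets independently from $\mu$. Write
$\wall(X)$ and $\cut(X)$ for the numbers of walls and cuts in the final set $X$.

\begin{lemma}\label{lm:Law}
The final set $X$ has the following law.
\begin{enumerate}
\item If $p=1/2$ and $\mu$ is uniform on the $3$-subsets, then $X$ is the equality
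set of a vertex, and $\PP(X)=8^{-D}4^{\wall(X)}$.
\item Let $y>0$ and $\xi=x/(1-x)$. If $p=\xi/(1+2\xi)$ and
$\mu(J)=y\,\xi^{|J|-4}$, then $\PP(X)=\Phi(y)^{-D}\,\xi^{\wall(X)}y^{\cut(X)}$ for
every equality set $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:Cut}, the final set determines all the earlier ones. In case (1)
every set has size $D$, so $\PP(X)=2^{-D}4^{-\cut(X)}$ with
$\cut(X)=D-\wall(X)$. In case (2), the total mass of $\mu$ is $y(x^{-4}-1)=1$. An
initial set $X_0$ has probability $\xi^{|X_0|}/(1+2\xi)^D$, and $1+2\xi=\Phi(y)$.
Each replacement multiplies both sides of the claimed formula by $\mu(J)$.
\end{proof}

To approach the bounds of Proposition~\ref{prop:Upper}, we thus look for rounds
after which $\wall(X)$ is typically much smaller than $D$.

\section{The geometry of many rounds}\label{sec:Geometry}

\subsection{Rounds are indexed by a tree}
Fix $T\ge1$. A \emph{node} is a word $\nu$ of length $|\nu|\le T$ over the alphabet
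$\{0,1\}^2$. For each node with $|\nu|<T$ we take two new elements
$e_\nu,e'_\nu$, and we let $U$ be the set of all these elements. For a point $u$ of
$2^U$, let $u_\nu\in\{0,1\}^2$ be its pair of coordinates at $e_\nu,e'_\nu$.

We say that $u$ \emph{reaches} the node $\nu=\alpha_1\dots\alpha_j$ if
$u_{\alpha_1\dots\alpha_{i-1}}=\alpha_i$ for $i=1,\dots,j$. These are $2j$
conditions on single coordinates, and we write $\dist_\nu(u)$ for the number of
them that fail. Thus $\dist_\nu$ is an \emph{affine} function, and it involves only
the coordinates that belong to proper prefixes of $\nu$.

A square is \emph{active of depth $j$} if, for some node $\nu$ of length $j<T$, its
directions are $e_\nu,e'_\nu$ and its corners reach $\nu$. Every point reaches
exactly one node of each length, so the active squares of depth $j$ partition
$2^U$. These partitions are our rounds, taken in the order $j=T-1,\dots,1,0$. Let
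$b_j\in(0,1)$ be the size of the cuts of depth $j$, chosen as in
Subsection~\ref{sub:Random}.

\subsection{The cuts come from a submodular function}
The slacks of a function satisfy many linear relations, so they cannot be
prescribed freely. The tree is designed to be compatible with these relations.

\begin{lemma}\label{lm:Beta}
There is a rational submodular function $\beta$ on $2^U$ that has slack $4-b_j$ on
the active squares of depth $j$, and slack greater than $4$ on all other squares.
In particular, $\Bx(\beta)$ is the polytope obtained from the $T$ rounds.
\end{lemma}

\begin{proof}
For a large integer $K$ set
\[
 \beta(u)=-\sum_{|\nu|<T}u_{e_\nu}u_{e'_\nu}\bigl(4-b_{|\nu|}+2\dist_\nu(u)\bigr)
          -K\sum_{\{i,k\}}u_iu_k ,
\]
where the last sum is over the $2$-subsets of $U$ that are not of the form
$\{e_\nu,e'_\nu\}$. Consider a square with directions $e_\nu,e'_\nu$. Since every
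$\dist_{\nu'}$ is affine, only the term indexed by $\nu$ contains the product of
these two coordinates. The slack is therefore $4-b_{|\nu|}+2\dist_\nu$. This equals
$4-b_{|\nu|}$ if the square is active, and exceeds $5$ otherwise. On any other
square the slack is $K$ plus a quantity that does not depend on $K$.
\end{proof}

\subsection{Few walls survive}
The four corners of an active square enter four different subtrees. For this reason
the earlier rounds act on them independently.

\begin{lemma}\label{lm:Survive}
For these rounds and any choice of $p$ and $\mu$, we have
$\EE[\wall(X)]\le3T^{-1/3}D$.
\end{lemma}

\begin{proof}
Let $c$ be the probability that a sample from $\mu$ omits a given element. Since
$\mu$ is symmetric and supported on proper subsets, $c\ge1/4$. Define $p_0=p$ and
$p_{r+1}=p_r-\frac c2p_r^4$.

For a node $\nu$, let $U_\nu\subset U$ consist of the elements attached to $\nu$ and
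to the words extending $\nu$. A \emph{$\nu$-fibre} is a maximal set of points that
reach $\nu$ and agree outside $U_\nu$. We identify it with $2^{U_\nu}$. An active
square of depth at least $|\nu|$ that meets a $\nu$-fibre is contained in it. Hence
the rounds of depth at least $|\nu|$ run inside each such fibre, with a law that
depends only on $\nu$, and they run independently on disjoint fibres. For
$s=\pm1$, let $\pi_\nu^s(w)$ be the probability that, after these rounds, the point
$w\in2^{U_\nu}$ of a $\nu$-fibre carries the wall $s\,g(w)\le1$.

We claim that the average of $\pi^s_\nu$ over $2^{U_\nu}$ is $p_{T-|\nu|}$, for both
signs $s$. This is clear for $|\nu|=T$. For $|\nu|<T$, write a point $w$ of
$2^{U_\nu}$ as its pair $\alpha=w_\nu$ together with its four restrictions
$w^{\alpha'}\in2^{U_{\nu\alpha'}}$, where $\alpha'\in\{0,1\}^2$. Let $s(\alpha)=1$
for $\alpha\in\{00,11\}$ and $s(\alpha)=-1$ otherwise. The four corners of the
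active square of depth $|\nu|$ through $w$ lie in four disjoint fibres, one for each
node $\nu\alpha'$. Therefore
\[
 \pi_\nu^s(w)=\pi^s_{\nu\alpha}(w^\alpha)
 -c\cdot\mathbf 1[s=s(\alpha)]
   \prod_{\alpha'\in\{0,1\}^2}\pi_{\nu\alpha'}^{s(\alpha')}(w^{\alpha'}).
\]
For a uniformly random $w$, the pair $\alpha$ and the four $w^{\alpha'}$ are
independent and uniform. Averaging gives the recursion for $p_r$, and the claim
follows by downward induction on $|\nu|$.

For the empty word we get $\EE[\wall(X)]=2p_TD$. Finally, the inequality
$(1-t)^{-3}\ge1+3t$ gives $p_{r+1}^{-3}\ge p_r^{-3}+3/8$. Hence
$2p_T\le2\,(8/(3T))^{1/3}\le3T^{-1/3}$.
\end{proof}

\begin{proposition}\label{prop:Box}
Let $U$ and $\beta$ be as above, and put $\rho=3T^{-1/3}$. Then
\[ \log_2v(\Bx(\beta))\ge(3-2\rho)D . \]
Moreover, for $y>0$, $\xi=x/(1-x)$ and $0<\tau<\xi$, we have
\[ \Psi_{|U|}(y)^{1/D}\ge\Phi(y)\,\frac{(\tau/\xi)^{\rho}}{1+2\tau}. \]
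\end{proposition}

\begin{proof}
Sample $X$ as in Lemma~\ref{lm:Law}(1). By Jensen's inequality and
Lemma~\ref{lm:Survive},
\[
 v(\Bx(\beta))\ge\EE\left[1/\PP(X)\right]=8^D\,\EE\bigl[4^{-\wall(X)}\bigr]
 \ge8^D4^{-\rho D}.
\]

Now sample $X$ as in Lemma~\ref{lm:Law}(2). If $g\in\Bx(\beta)$ has equality set
$X$, then the tight squares of $\beta+g$ are exactly those whose cuts lie in $X$.
Their equations are independent. So each set of cuts that occurs in some $X$ gives
its own face of $\calS_{|U|}$, of codimension $\cut(X)$. Each point carries at most
one wall, and so
\[
 (1+2\tau)^D\,\Psi_{|U|}(y)\ge\sum_X\tau^{\wall(X)}y^{\cut(X)}
 =\Phi(y)^D\,\EE\bigl[(\tau/\xi)^{\wall(X)}\bigr]
 \ge\Phi(y)^D(\tau/\xi)^{\rho D}. \qedhere
\]
\end{proof}

\section{From vertices to extreme rays}\label{sec:Rays}

A vertex of $\Bx(\beta)$ is determined with the help of the walls and of the given
function $\beta$. An extreme ray has to be determined by its tight squares alone.
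We first trade the walls for bounds on the differences $\partial_ig$. We then
realize those bounds, and the function $\beta$ itself, by tight squares.

\subsection{Two sparse sets dominate}
Both steps rely on a small connected set of reference points next to almost every
point.

\begin{lemma}\label{lm:Dominate}
For every $\varepsilon\in(0,1)$ there are a finite set $A$ and pairwise disjoint
sets $\calD_0,\calD_1,\calM\subset2^A$ such that:
\begin{enumerate}
\item $\calD_0$ and $\calD_1$ are connected;
\item every point of $\calM$ has a larger and a smaller neighbour in each of
$\calD_0$ and $\calD_1$;
\item $|\calM|-1\ge(1-\varepsilon)2^{|A|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=A'\sqcup A''$, where $A'=(\ZZ/m)\times\{1,\dots,q\}$ and $|A''|=q$. For
$a=(a',a'')$, let $h(a)\in\ZZ/m$ be the sum of the first coordinates of the elements
of $a'$. Choose two distinct residues $r_0,r_1$ whose preimages together have
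density at most $2/m$. Put $o_0=\varnothing$ and $o_1=A''$, and define
\[
 \calD_i=\{a:a''=o_i\}\ \cup\ \{a: h(a)=r_i,\ a''\ne o_{1-i}\}.
\]
These sets are disjoint. From any point of $\calD_i$ we can move $a''$ monotonically
to $o_i$ inside $\calD_i$, and then vary $a'$ freely. This proves (1).

Let $\calM$ consist of the points outside $\calD_0\cup\calD_1$ for which $a'$ meets
every row $\{r\}\times\{1,\dots,q\}$ in a non-empty proper subset. From such a point
we can reach any value of $h$ by adding one element of $A'$, and also by removing
one. This proves (2). The complement of $\calM$ has density at most
$2/m+(2m+2)2^{-q}$. Taking first $m$ and then $q$ large gives (3).
\end{proof}

From now on, the subscript of $\calD$ is read modulo $2$.

\subsection{From walls to differences}
For a submodular function $\gamma$ on $2^E$ we define the polytope
\[
 \Lip(\gamma)=\{\,g:2^E\to\RR \;:\; g(\varnothing)=0,\
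 |\partial_ig|\le2\text{ on all edges},\ \gamma+g\text{ is submodular}\,\}.
\]

\begin{proposition}\label{prop:Lip}
Let $\beta$ be a rational submodular function on $2^U$, with $|U|\ge2$, and let
$\varepsilon\in(0,1)$. There are a finite set $E\supset U$ and a rational submodular
function $\gamma$ on $2^E$ such that
\[
 \frac{\log_2v(\Lip(\gamma))}{2^{|E|}}
 \ge(1-\varepsilon)\,\frac{\log_2v(\Bx(\beta))}{2^{|U|}} .
\]
\end{proposition}

\begin{proof}
Take $A,\calD_0,\calD_1,\calM$ from Lemma~\ref{lm:Dominate}, fix $a_0\in\calM$, and
let $E=U\sqcup A$. For each $a\subset A$ we define functions $\beta_a$ and
$g(\cdot,a)$ on $2^U$ as follows.
\[
\begin{array}{l|c|c}
 & \beta_a(u) & g(u,a)\\ \hline
 a\in\calM\setminus\{a_0\} & \beta(u) & \text{any vertex of }\Bx(\beta)\\
 a=a_0 & 0 & 1\\
 a\in\calD_i & -4\binom{|u|}{2} & (-1)^{|u|+|a|+i}\\
 \text{otherwise} & -4\binom{|u|}{2} & 0
\end{array}
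\]
Let $\gamma$ be the function that Lemma~\ref{lm:Fibres} builds from the $\beta_a$.
We take the integer $K$ so large that $\gamma$ has slack at least $4$ on every square
with a direction in $A$. Then $\gamma$ is submodular, and
$g-g(\varnothing)\in\Lip(\gamma)$ for every choice of vertices in the first line.

Let $g'$ be a vertex of the smallest face of $\Lip(\gamma)$ that contains
$g-g(\varnothing)$, and put $H=g'-g$. Then $H$ is constant along every edge on which
$g$ changes by $2$, and $\delta_\sigma H=0$ whenever $\sigma$ is tight for
$\gamma+g$. We show that $H$ is constant on $2^U\times\calM$.

The set $2^U\times\calD_i$ is connected and $g$ alternates on it, so $H$ takes a
single value $c_i$ there. Suppose that $a\in\calM$ and
$g(u,a)=(-1)^{|u|+|a|+i}$. Comparing with a neighbour of $a$ in $\calD_i$ gives
$H(u,a)=c_i$. On the fibre over $a_0$, the function $H$ thus alternates between $c_0$
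and $c_1$. The squares in this fibre are tight, so $c_0=c_1$.

For $a\in\calM\setminus\{a_0\}$, the function $H(\cdot,a)-c_0$ now vanishes wherever
$|g(\cdot,a)|=1$, and it has zero slack on the tight squares of $\beta+g(\cdot,a)$.
Since $g(\cdot,a)$ is a vertex of $\Bx(\beta)$, this function is zero.

Hence $g(u,a)=g'(u,a)-g'(\varnothing,a_0)+1$ for all $a\in\calM$, so $g'$ determines
the chosen vertices. We conclude that
$v(\Lip(\gamma))\ge v(\Bx(\beta))^{|\calM|-1}$.
\end{proof}

\subsection{One truncation fixes the scale}
If $F_0$ is submodular and decreasing, then $\min(F_0,c)$ is submodular for every
constant $c$. Indeed, let $h_0\ge h_1,h_2\ge h_3$ be the values of $F_0$ on a square.
The function $\varphi=\min(\cdot,c)$ is concave and non-decreasing, so
\[
 \varphi(h_1)+\varphi(h_2)\ge\varphi(h_0)+\varphi(h_1+h_2-h_0)
 \ge\varphi(h_0)+\varphi(h_3).
\]
Such a truncation encodes an arbitrary decreasing integer function in tight squares.

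\begin{lemma}\label{lm:Scale}
Let $\psi:2^B\to\ZZ$ be decreasing, with $\psi(\varnothing)=0$ and $\psi(B)=-r<0$.
Let $|Z|\ge r+1$, and let $F$ be a function on $2^{B\sqcup Z}$ such that
\[ F(w,z)=\min(\psi(w)-|z|,\,-r)\qquad\text{for }|z|\le r+1. \]
There is a square $\sigma_0$ in this region, with $\delta_{\sigma_0}F=1$, that has
the following property. If every tight square of $F$ is tight for $F'$, and
$s=\delta_{\sigma_0}F'$, then $F'-sF$ agrees with a modular function on the region
$|z|\le r+1$.
\end{lemma}

\begin{proof}
Fix $k\in Z$, and consider the points $(w,z)$ with $k\notin z$ and $|z|\le r$. The
difference $\partial_kF$ equals $0$ where $\psi(w)-|z|>-r$, and it equals $-1$ on the
rest. The first set is closed under taking subsets. The second set is closed under
enlarging $w$, and it contains all the points $(B,z)$. So both sets are connected.
Two neighbours in the same set span, together with the direction $k$, a tight square
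of $F$. Hence $\partial_kF'$ takes a single value $m_k$ on the first set, and a single
value $m_k-s_k$ on the second.

For $k\ne k'$, choose $z$ of size $r-1$ that avoids both. The square with bottom
corner $(\varnothing,z)$ and directions $k,k'$ has slack $1$ for $F$. Its slack for
$F'$ equals both $s_k$ and $s_{k'}$. Let $\sigma_0$ be one of these squares. Then
$s_k=s$ for all $k$, so $\partial_k(F'-sF)$ is the constant $m_k$. Finally,
$F(\cdot,\varnothing)$ is constant, so $F'(\cdot,\varnothing)$ is modular.
\end{proof}

\subsection{From differences to modular pairs}
We stack many vertices of $\Lip(\gamma)$ between reference fibres, so that the bounds
$|\partial_ig|\le2$ become submodular inequalities.

\begin{proposition}\label{prop:Rays}
Let $\gamma$ be a rational submodular function on $2^E$, with $E\neq\varnothing$. Then
\[
 \liminf_{n\to\infty}\frac{\log_2t_n}{2^n}\ge\frac{\log_2v(\Lip(\gamma))}{2^{|E|}} .
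\]
\end{proposition}

\begin{proof}
We may assume $\gamma(\varnothing)=0$. Fix $\varepsilon\in(0,1)$, take
$A,\calD_0,\calD_1,\calM$ from Lemma~\ref{lm:Dominate}, and fix $a_0\in\calM$. We work
on the ground set $E\sqcup A\sqcup Z$, with points $(u,a,z)$, where $N=|Z|$ is large.
A \emph{fibre} is a pair $(a,z)$. Note that the functions $0$ and
$g^\pm(u)=\pm2|u|$ belong to $\Lip(\gamma)$.

\smallskip
\emph{The construction.} Let $L$ be a positive integer, to be fixed below. For
$|z|\ge L$, put $j=|z|-L$, and call $\eta=|a|+j$ the \emph{height} of the fibre. The
fibre is \emph{free} if $a\in\calM\setminus\{a_0\}$ and $L<|z|<N-|A|$. Set
\[
 g_{a,z}=\begin{cases}
 \text{any vertex of }\Lip(\gamma) & \text{if $(a,z)$ is free},\\
 g^- & \text{if }a=a_0\text{ or }a\in\calD_\eta,\\
 g^+ & \text{if }a\in\calD_{\eta+1},\\
 0 & \text{otherwise}.
 \end{cases}
\]
With $K=8|E|$, define for $|z|\ge L$
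\begin{align*}
 G(u,a,z)&=\gamma(u)+g_{a,z}(u)-4\eta|u|-K\,\theta(a,j),\\
 \theta(a,j)&=\tbinom{|a|}{2}+\mathbf 1[a\ne a_0]\tbinom j2+Nj\,(1+|a|)^2 .
\end{align*}
At $j=0$ this is a rational function $G_0(u,a)$ that does not depend on $z$, $L$, $N$
or the chosen vertices. For $|z|<L$ we put $G(u,a,z)=G_0(u,a)$.

We check that $G$ is submodular, beginning with the squares in the region $|z|\ge L$.
\begin{enumerate}
\item[(i)] If both directions are in $E$, the slack is that of $\gamma+g_{a,z}$.
\item[(ii)] If exactly one direction $i$ is in $E$, the square joins a fibre that
carries some $g$ to a larger fibre that carries some $g'$. Its slack is
$4+\partial_ig(u)-\partial_ig'(u)\ge0$.
\item[(iii)] If no direction is in $E$, the terms $g_{a,z}(u)$ contribute at least
$-K$, and $\gamma(u)-4\eta|u|$ contributes $0$. The slack of $-\theta$ is at least
$1+2Nj-\binom j2\ge1$ for two directions in $A$. It is at least $3N-j\ge1$ for one
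direction in $A$ and one in $Z$. It equals $\mathbf 1[a\ne a_0]$ for two directions in
$Z$. In this last case, if $a=a_0$, all four fibres carry $g^-$ and the square is
tight.
\end{enumerate}
In particular $G_0$ is submodular, which settles the region $|z|\le L$. The remaining
squares have $|z|=L-1$ at the bottom and $|z|=L+1$ at the top. There the functions $g$
contribute at least $-4|u|$, the term $-4\eta|u|$ contributes $4|u|$, and $-K\theta$
contributes a positive amount.

Choose positive integers $M$ and $K_0$ such that
$\psi(u,a)=MG_0(u,a)-K_0(|u|+|a|)$ is integer-valued and strictly decreasing. Let
$-r$ be its minimum, and fix $L=r+1$. These numbers do not depend on $N$. The function
\[ F_0=MG-K_0(|u|+|a|)-|z| \]
is submodular. Its differences at the empty set are negative, so it is decreasing.
Hence $F=\min(F_0,-r)$ is submodular, and it satisfies the hypothesis of
Lemma~\ref{lm:Scale} with $B=E\sqcup A$. On the region $|z|\ge L$ we have $F=F_0$, so
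$F$ and $G$ have the same tight squares there.

\smallskip
\emph{Choice of a ray.} Write $F$ as a sum of generators of extreme rays. Each summand
is tight on all tight squares of $F$, and some summand $F'$ has
$\delta_{\sigma_0}F'>0$. By Lemma~\ref{lm:Scale}, we can rescale $F'$ and add a modular
function so that $H=F'-F$ vanishes for $|z|\le L$. This region contains $\sigma_0$ and
all sets of size at most one, and $F$ does not depend on the chosen vertices there. So
the normalized function $F'$ is determined by its ray.

Let $\bar H(a,z)$ denote the function $u\mapsto H(u,a,z)-H(\varnothing,a,z)$. We will
prove that $\bar H$ vanishes on every free fibre. Call a pair of neighbouring fibres
\emph{flat} if the smaller one carries $g^-$ and the larger one carries $g^+$. By (ii),
all squares joining a flat pair are tight, so $\bar H$ is the same on both fibres.

\smallskip
\emph{First claim: let $0\le\eta<N-L$. Then $\bar H$ takes a single value $H_\eta$ on
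the fibres $(a,z)$ with $a\in\calD_\eta$ and height $\eta$ or $\eta+1$. Moreover,
$H_\eta=0$ if $\eta\le|a_0|+1$.}

Fix $a\in\calD_\eta$. If $|a|\le\eta$, the sets $z$ in question form two consecutive
layers of $2^Z$. These layers are connected through flat pairs, so $\bar H$ takes a
single value $H_{a,\eta}$ on them. It is zero when $|a|=\eta$, since then the lower
layer is $|z|=L$. If $|a|>\eta$, the only possible layer is $|z|=L$, and we put
$H_{a,\eta}=0$.

Let $a\subset a'$ be neighbours in $\calD_\eta$. If $|a|\le\eta$, take $z$ such that
$(a,z)$ has height $\eta$. Then $(a,z),(a',z)$ is a flat pair, so
$H_{a,\eta}=H_{a',\eta}$. If $|a|>\eta$, both values are zero. As $\calD_\eta$ is
connected, $H_{a,\eta}$ does not depend on $a$. Since $\calD_\eta$ contains a set of
size $|a_0|+1$, the last assertion follows as well.

\smallskip
\emph{Second claim: $H_\eta=0$ for all $0\le\eta<N-L$.}

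A fibre $(a_0,z)$ of height $\eta$ forms a flat pair with $(a',z)$, where $a'$ is a
larger neighbour of $a_0$ in $\calD_\eta$. Hence $\bar H(a_0,z)=H_\eta$. The tight
squares found in (iii) give
\[ H_{\eta}-2H_{\eta+1}+H_{\eta+2}=0\qquad\text{for }|a_0|\le\eta<N-L-2 . \]
The two initial values vanish by the first claim, and so do all the others.

\smallskip
\emph{Third claim: $\bar H(a,z)=0$ for every free fibre.}

The height of a free fibre satisfies $1\le\eta<N-L$. Choose a larger neighbour
$a'\in\calD_\eta$ and a smaller neighbour $a''\in\calD_{\eta-1}$ of $a$. The fibre
$(a',z)$ carries $g^+$, the fibre $(a'',z)$ carries $g^-$, and $\bar H$ vanishes on both.

If $\partial_ig_{a,z}(u)=-2$, then by (ii) the corresponding square towards $(a',z)$ is
tight. If $\partial_ig_{a,z}(u)=2$, then the one towards $(a'',z)$ is tight. In either
case $\bar H(a,z)$ is constant along that edge. By (i), it also has zero slack on the
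tight squares of $\gamma+g_{a,z}$. Since $g_{a,z}$ is a vertex of $\Lip(\gamma)$, the
claim follows.

\smallskip
By the third claim, the ray of $F'$ determines $g_{a,z}$ on every free fibre. Distinct
choices of vertices therefore give distinct rays. As $N\to\infty$, the number of free
fibres is $(|\calM|-1)(1-o(1))2^N$. With $n=|E|+|A|+N$ we obtain
\[ \log_2t_n\ge(1-\varepsilon-o(1))\,2^{n-|E|}\log_2v(\Lip(\gamma)), \]
and $\varepsilon$ was arbitrary.
\end{proof}

\subsection{The growth rates}
We restate Theorem~\ref{thm:MainIntro} and complete its proof.

\begin{theorem}\label{thm:Main}
We have $t_n\le8^{2^n}$ and $t_n^{1/2^n}\to8$. For every $y>0$, we have
$\Psi_n(y)\le\Phi(y)^{2^n}$ and $\Psi_n(y)^{1/2^n}\to\Phi(y)$.
\end{theorem}

\begin{proof}
The upper bounds are in Proposition~\ref{prop:Upper}.
Propositions~\ref{prop:Box}, \ref{prop:Lip} and~\ref{prop:Rays} give
\[ \liminf_{n\to\infty}\frac{\log_2t_n}{2^n}\ge(1-\varepsilon)(3-6T^{-1/3}) \]
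for all $T\ge1$ and $\varepsilon\in(0,1)$, which proves the first limit.

By Lemma~\ref{lm:Fibres}, the sequence $\Psi_n(y)^{1/2^n}$ is non-decreasing, so it
converges. Letting $T\to\infty$ in Proposition~\ref{prop:Box} shows that its limit is at
least $\Phi(y)/(1+2\tau)$. Now let $\tau\to0$.
\end{proof}

\section{Applications and future directions}\label{sec:Applications}

\subsection{Generalized permutohedra}
Addition in $\calS_n$ is Minkowski addition of generalized permutohedra in $\RR^n$,
taken up to translation. The rays correspond to the indecomposable ones, and the faces
correspond to their normal fans; see \cite{pos09,mpssw09}. These fans are also known as
submodular rank tests.

\begin{corollary}
Up to translation and dilation, there are $8^{(1+o(1))2^n}$ Minkowski indecomposable
generalized permutohedra in $\RR^n$. The number of normal fans of generalized
permutohedra in $\RR^n$ is $\kappa^{(1+o(1))2^n}$, where
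\[ \kappa=\Phi(1)=\frac{2^{1/4}+1}{2^{1/4}-1}=11.57\ldots \]
\end{corollary}

Since Theorem~\ref{thm:Main} holds for all $y$, it also locates the bulk of the
$f$-vector of $\calS_n$.

\begin{corollary}
Let $\omega=1/\bigl(4(2^{1/4}-2^{-1/4})\bigr)=0.7177\ldots$ For every $\varepsilon>0$,
the proportion of faces of $\calS_n$ whose codimension lies between
$(\omega-\varepsilon)2^n$ and $(\omega+\varepsilon)2^n$ tends to $1$.
\end{corollary}

\begin{proof}
Differentiation gives $\omega=\Phi'(1)/\Phi(1)$. For $y>1$, the proportion of faces of
codimension above $(\omega+\varepsilon)2^n$ is at most
$y^{-(\omega+\varepsilon)2^n}\Psi_n(y)/\Psi_n(1)$. The $2^n$-th root of this bound tends
to $y^{-\omega-\varepsilon}\Phi(y)/\Phi(1)$, which is less than $1$ for $y$ close to $1$.
The other tail is treated in the same way with $y<1$.
\end{proof}

\subsection{Finer estimates and other cones}
Our results count the extreme rays, but they do not classify them. They also say little
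about small $n$: for instance, $\log_2t_5/2^5$ is only about $0.53$. The tree of
Section~\ref{sec:Geometry} spends a number of elements exponential in $T$ on $T$ rounds,
so the error term from our proof is weak.

\begin{question}
How fast does $3-2^{-n}\log_2t_n$ tend to zero?
\end{question}

The constant $8$ is twice the number of terms in a submodular inequality, and the proof
of Proposition~\ref{prop:Upper} uses nothing else about these inequalities. For the cone
of metrics on $n$ points, whose inequalities have three terms, the same argument bounds
the number of rays by $6^{(1+o(1))\binom n2}$.

\begin{problem}
Decide whether the cone of metrics on $n$ points has $6^{(1+o(1))\binom n2}$ extreme
rays.
\end{problem}

\begin{thebibliography}{MPSSW09}

\bibitem[BPP15]{bpp15}
N.~Bansal, R.~A. Pendavingh and J.~G. van der Pol,
\emph{On the number of matroids}, Combinatorica \textbf{35} (2015), 253--277.

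\bibitem[Edm70]{edm70}
J.~Edmonds, \emph{Submodular functions, matroids, and certain polyhedra}, in:
Combinatorial Structures and their Applications, Gordon and Breach, 1970, 69--87.

\bibitem[FV25]{fv25}
T.~Faustini and A.~Vargas, \emph{Almost-valuative invariants of connected split
matroids: The \texttt{cd}-index}, arXiv:2512.05250.

\bibitem[FS25]{fs25}
L.~Ferroni and B.~Schr\"oter, \emph{Face enumeration for split matroid polytopes},
arXiv:2310.05487.

\bibitem[GYY80]{gyy80}
R.~L. Graham, A.~C. Yao and F.~F. Yao, \emph{Information bounds are weak in the
shortest distance problem}, J. ACM \textbf{27} (1980), 428--444.

\bibitem[JS17]{js17}
M.~Joswig and B.~Schr\"oter, \emph{Matroids from hypersimplex splits},
J. Combin. Theory Ser. A \textbf{151} (2017), 254--284.

\bibitem[Knu74]{knu74}
D.~E. Knuth, \emph{The asymptotic number of geometries},
J. Combin. Theory Ser. A \textbf{16} (1974), 398--400.

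\bibitem[LPP25]{lpp25}
G.~Loho, A.~Padrol and G.~Poullot, \emph{Many rays of the submodular cone},
preprint, 2025.

\bibitem[MPSSW09]{mpssw09}
J.~Morton, L.~Pachter, A.~Shiu, B.~Sturmfels and O.~Wienand,
\emph{Convex rank tests and semigraphoids},
SIAM J. Discrete Math. \textbf{23} (2009), 1117--1134.

\bibitem[Ngu78]{ngu78}
H.~Q. Nguyen, \emph{Semimodular functions and combinatorial geometries},
Trans. Amer. Math. Soc. \textbf{238} (1978), 355--383.

\bibitem[Pos09]{pos09}
A.~Postnikov, \emph{Permutohedra, associahedra, and beyond},
Int. Math. Res. Not. (2009), no.~6, 1026--1106.

\bibitem[R\"od85]{rod85}
V.~R\"odl, \emph{On a packing and covering problem},
European J. Combin. \textbf{6} (1985), 69--78.

\bibitem[Sha71]{sha71}
L.~S. Shapley, \emph{Cores of convex games},
Internat. J. Game Theory \textbf{1} (1971), 11--26.

\bibitem[Spe95]{spe95}
J.~Spencer, \emph{Asymptotic packing via a branching process},
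Random Structures Algorithms \textbf{7} (1995), 167--172.

\bibitem[Stu05]{stu05}
M.~Studen\'y, \emph{Probabilistic Conditional Independence Structures}, Springer, 2005.

\bibitem[SBK00]{sbk00}
M.~Studen\'y, R.~R. Bouckaert and T.~Ko\v{c}ka, \emph{Extreme supermodular set
functions over five variables}, research report, Institute of Information Theory and
Automation, Prague, 2000.

\end{thebibliography}

\end{document}
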